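\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}

\begin{document}

\title{The Severi Problem for Multiples of a K3 Polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $m$ there is a number $g_0(m)$ such that the Severi variety $V_{mL,g}$ on a general polarized K3 surface $(X,L)$ of any degree is irreducible for $g_0(m)\le g\le p_a(mL)$. As a consequence, the universal Severi variety is irreducible in the same range.
\end{abstract}

\maketitle

\section{Introduction}

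Let $(X,L)$ be a general polarized K3 surface of genus $p$, and let $V_{mL,g}\subset|mL|$ be the Severi variety of integral curves of geometric genus $g$. It is nonempty of pure dimension $g$ for $0\le g\le p_a(mL)=m^2(p-1)+1$ \cite{C1,DS}. The Severi problem asks whether it is irreducible when $g>0$. For $m=1$, Chen \cite{C3} carried out the first step of Harris' approach \cite{H}: every component degenerates to genus $g-1$ and is therefore generically nodal. He left the case $m>1$ open. We prove the following.

\begin{thm}\label{main}
For every $m\ge1$ there is a number $g_0(m)$, independent of $p$, with the following property. On a general polarized K3 surface $(X,L)$ of genus $p$, the variety $V_{mL,g}$ is irreducible and its general member is nodal for all $g_0(m)\le g\le p_a(mL)$.
\end{thm}

The nodes of an integral curve on a K3 surface can be smoothed independently. The general member of a Severi variety of positive genus on any K3 surface is immersed, and so deforms with $(X,L)$. Hence we obtain:

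\begin{cor}
Let $g_0(m)\le g\le p_a(mL)$. The universal Severi variety of genus $g$ curves in $|mL|$ over the moduli space of polarized K3 surfaces of genus $p$ is irreducible. If $g>g_0(m)$, then $V_{mL,g-1}\subset\overline V_{mL,g}$ for $(X,L)$ general.
\end{cor}

For $m=1$, irreducibility was proved for $g$ above roughly $3p/4$ by Ciliberto and Dedieu \cite{CD}, and for $g\ge4$ by Bruno and Lelli-Chiesa \cite{BLC}. For $m>1$, the results of Keilen \cite{Kei} and Kemeny \cite{Kem} treat curves with few nodes. They allow about $\frac{12}{121}m^2p$ and $\frac16mp$ nodes, respectively (see \cite[\S1]{CD}). So the number of genera they leave open grows linearly with $p$, whereas Theorem \ref{main} leaves a bounded number. The universal problem for $m>1$ was raised by Dedieu \cite{D} in connection with rational self-maps.

Our bound is effective but very large, and we prove nothing for $g<g_0(m)$. Some dependence on $m$ is necessary. For $p=2$ and $m\ge3$, the preimages of rational plane curves of degree $m$ form a component of $V_{mL,3m-1}$. To get a second component, start from such a plane curve tangent once to the branch sextic, and smooth one node of its preimage off the ramification curve. Thus $g_0(m)\ge3m$.

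As in \cite{BL,C2,C3}, we specialize to an elliptic K3 surface, but we choose one without multisections of small degree. The limit of $V_{mL,g}$ has many components, and the curves in them can have multiple rational components that we cannot describe. We pass from one limit component to another by taking zero divisors of period functions, and we show that all these rational components can be absorbed in this way. Splitting off a fiber by linear conditions comes from \cite{H,CH,Bu}. The plan of joining the components of a reducible limit, and the use of genus two covers of a fiber for this purpose, appear in Zahariuc's work on primitive classes on abelian surfaces \cite{Z}. The cyclic cover of a nodal fiber is used as in \cite{BL}.

\subsection*{Conventions}
The ground field is $\BC$, and $L$ is primitive and ample. A \emph{Severi component} is the closure, in its linear system, of a component of a Severi variety. A \emph{ghost} of a stable map is a contracted component. A node is \emph{simple} if its two branches are immersed and transversal. The \emph{cycle} of $f:C\to X$ is $f_*C$. The holomorphic symplectic form is $\sigma$.

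We use the following standard facts \cite{HM,DS,KT}. A first order deformation $\xi$ of a map gives a form $\eta_\xi=\sigma(\xi,df)\in H^0(\omega_C)$. The map $\xi\mapsto\eta_\xi$ is bijective for an immersion, and it is injective on the tangent space at a general point of any family of birational maps. The space of stable maps of genus $g$ to a K3 surface has dimension at least $g$ everywhere. At an immersion of a nodal curve it is smooth of dimension $g$, and the relative space is smooth over the deformations of $(X,L)$. The general member of a Severi component of positive genus is immersed and avoids any given finite set, and its branches are transversal to any given curve.

\section{Proof of Theorem \ref{main}}

Fix $m$ and put $d=m+4$. We may assume $p\ge3$, since $g_0(m)$ will exceed $m^2+1$. Let $X_0$ be a very general K3 surface whose Picard lattice has a basis $L,F$ with intersection matrix
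\[
\begin{bmatrix}2p-2&d\\ d&0\end{bmatrix}
\]
and with $L$ nef. A generator of $L^\perp$ has square at most $-L^2\le-4$, so $L$ is ample. Every image of $F$ under an isometry meets all classes in multiples of $d$. So no reflection lowers $LF$, and $F$ is nef. It defines an elliptic fibration $\pi:X_0\to\PP^1$ whose Jacobian is a very general Weierstrass K3 surface. Thus $\pi$ has $24$ nodal fibers and monodromy $SL_2(\BZ)$.

The \emph{degree} of a curve is its intersection number with $F$. All curves below have degree at most $md$. A horizontal curve has degree at least $d$, so a stable map of class $mL$ has at most $m$ horizontal components.

Let $\X\to\Delta$ be a general one-parameter deformation of $(X_0,L)$ over a small disc, with coordinate
\[
t=\int_F\sigma_t .
\]
A \emph{family} of genus $g$ is an irreducible component of the closure of $\bigcup_{t\ne0}V_{mL,g}(X_t)$ that dominates $\Delta$. It has dimension $g+1$.

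\begin{lem}\label{general}
Let $\Gamma$ be the normalization of a general member of a Severi component on $X_0$ of degree $k>0$ and genus $>2k$. Then $\Gamma$ is not hyperelliptic and its image is nodal. The cover $\Gamma\to\PP^1$ is simply branched, and the joint monodromy on its sheets and on $H_1(F,\BZ)$ is $S_k\times SL_2(\BZ)$.
\end{lem}

\begin{proof}
Write $\sigma=dz\wedge dw$ near a critical point $q$, with $w$ a coordinate on $\PP^1$. The derivative of the critical value along $\xi$ is $\pm(\eta_\xi/dz)(q)$. Hence all critical values vary with $\Gamma$.

Suppose that $\Gamma$ is hyperelliptic. By the Castelnuovo--Severi inequality, $\pi$ factors through the hyperelliptic map. The conjugate pairs then trace a rational multisection of $\mathrm{Pic}^2(X_0/\PP^1)$. This surface is not uniruled, and it has no section because $d>2$. So the multisection is fixed and has a critical value, which is a contradiction.

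Thus $\omega_\Gamma$ is very ample, and the formula above shows that $\Gamma\to\PP^1$ is simply branched. Loops around its critical values generate $S_k\times1$, and loops around the nodal fibers generate $1\times SL_2(\BZ)$. Since $S_k$ is primitive and $k\ge5$, Castelnuovo--Severi also excludes a $g^1_3$. So $\omega_\Gamma$ separates any three points, and the image is nodal \cite[Theorem B.4]{DS}.
\end{proof}

A \emph{tooth} is an elliptic component $E$ of a stable map that covers a smooth fiber. Its \emph{lattice} is the image of $H_1(E)$ in $H_1(F)$. The tooth is \emph{cyclic} if the quotient is cyclic, and we denote it by $F$ if it maps isomorphically. A \emph{comb} consists of a curve $\Gamma$ as in Lemma \ref{general} and teeth over distinct general fibers, each attached to $\Gamma$ at two or more simple nodes. A comb is an immersion without separating nodes, so it lies on a unique Severi component of its genus. We call this the \emph{component of the comb}. Teeth of combs are attached twice unless we say otherwise.

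\begin{prop}\label{split}
There is a number $h_0=h_0(m)>3md$ with the following property. Let $V_0$ be a normal finite cover of a Severi component on $X_0$ of degree $k$ and genus $h\ge h_0$. Then there is a chain $V_0,V_1,\dots,V_r$, each a divisor in the normalization of the preceding one, such that:
\begin{enumerate}
\item For $0<i<r$, the general stable limit along $V_i$ is irreducible with one node. We normalize this node, so that $V_i$ covers a Severi component of genus $h-i$.
\item The general stable limit along $V_r$ is $\Gamma\cup E$, where $\Gamma$ is general in a Severi component, $h-k\le g(\Gamma)<h$, and $E$ is a tooth. Either this is a comb, or $E$ is attached once, at a critical point of $\Gamma\to\PP^1$.
\end{enumerate}
Suppose moreover that, over $V_0$, some of the points lying over a fixed curve $Z$ are marked, at most $m$ of them over horizontal components of $Z$. Then we can arrange that all marked points specialize to $\Gamma\setminus E$.
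\end{prop}

Put $h_1=h_0+md$. We call a Severi component on $X_0$ \emph{standard} if it properly contains the component of a comb $\Gamma\cup F\cup E$ with $g(\Gamma)\ge h_1$ and $E$ cyclic.

\begin{prop}\label{unique}
There is at most one standard component of each class and genus.
\end{prop}

\begin{prop}\label{exist}
Let $g\ge g_0(m):=m(h_1+14m^3d+1)$. The central fiber of every family of genus $g$ contains a standard component of genus $g$.
\end{prop}

These propositions imply the theorem. All families of genus $g$ pass through the general member of the same standard component, which is an integral nodal curve of genus $g$. The relative space of stable maps is smooth over $\Delta$ at its normalization. Hence there is only one family, and its general member is nodal. The monodromy around $t=0$ therefore permutes the components of $V_{mL,g}(X_t)$ transitively. It also fixes the component that contains a section through our smooth point. So $V_{mL,g}(X_t)$ is irreducible.

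\section{Proof of Proposition \ref{split}}

We begin with some tools, which are used again in \S\ref{last}.

\subsection*{Pieces}
Let $\zeta$ be a point of a normal finite cover of a Severi component or of a family. The stable limits over $\zeta$ form a compact connected set. Draw some small circles on components that persist throughout this set, such as components birational onto a curve of multiplicity one in the cycle. After a finite cover, the circles can be followed on all nearby curves. They cut these curves into \emph{pieces}, whose arithmetic genera and relative homology classes are constant. A holomorphic function defined by means of pieces near the set of limits descends to a neighborhood of $\zeta$, by normality. We pass to such finite covers without comment.

At a node with local equation $uv=s$, take coordinates on the surface with $\sigma=dx\wedge dy$ and expand $x,y$ in $u,v$. This gives, around the vanishing cycle,
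\begin{equation}\label{neck}
\oint y\,dx=s\,\kappa,\qquad \kappa|_{s=0}=\pm2\pi i\,\sigma(f_u,f_v),
\end{equation}
with $\kappa$ holomorphic. If the node separates off a curve of class $aL+bF$ in $\X$, the left side is $\pm bt$ by Stokes' theorem. On a fixed surface it is zero for every separating node. In particular, a simple separating node cannot be smoothed on a fixed surface.

Choose A-cycles $\alpha_i$ on the immersed components of positive genus, and primitives $\theta$ of $\sigma$ near them. The \emph{actions} $a_i=\oint_{\alpha_i}\theta$ are holomorphic functions, and $da_i(\xi)=\oint_{\alpha_i}\eta_\xi$ on a fixed surface.

\subsection*{Free components}
Some components of positive genus of a varying stable map are \emph{free} if they map onto distinct curves of the same genera, and these curves vary independently in dense subsets of Severi components. Free components are immersed and transversal to each other, no three of them have a common point, and their actions are independent.

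Let $b_1$ be the first Betti number of the dual graph of a stable map of genus $g$. The cycles move in dimension at most the sum of the genera of their distinct components, and this sum is at most $g-b_1$. If they move in dimension $g-b_1$, all components of positive genus are free.

\begin{lem}\label{tree}
Let smooth curves degenerate over a disc to $C'\cup_qT$, where $q$ is a separating node and $T$ is of compact type. Let $\eta$ be a nonzero holomorphic family of forms with zero A-periods on $T$. On each component of $T$, the leading term of $\eta$ has exactly one pole, at the node pointing to $C'$. The order of vanishing of $\eta$ along components increases strictly away from $C'$. If $\eta|_{C'}(q)\ne0$, then on every chain of rational components starting at $q$ the leading terms have a double pole and no zero, and their orders of vanishing do not depend on $\eta$.
\end{lem}

\begin{proof}
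At a separating node, $\eta=\sum_{j\ne0}c_ju^j\,du/u$. Substitute $u=s/v$. If the leading term on the $u$-branch has a pole, then $\eta$ vanishes to lower order on the $v$-branch, and its leading term there is regular at the node. If the latter is also nonzero at the node, the pole is double and the two orders differ by the order of $s$. A leading term with zero A-periods must have a pole. Now argue inwards from the ends of $T$ for the first assertions, and outwards from $q$ for the last.
\end{proof}

\begin{lem}\label{nobridge}
Let $f$ be the general stable limit along a divisor $D$ of a normalized Severi component on a K3 surface. Let $q$ be a separating node on a component $C'$ of positive genus, and suppose that the curve $T$ beyond $q$ is of compact type. Then $C'$ and the components of positive genus of $T$ are not free along $D$.

In particular, if a node of $f$ joins a component of positive genus to itself, then $f$ has no other node.
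\end{lem}

\begin{proof}
Suppose that they are free. Since $q$ is not simple, and no three free components meet, a chain of rational curves leads from $q$ to a noncontracted rational component $T_1$. Choose coordinates at a general point of its image so that the image is $y=0$. Let $c$ be a point near $T_1$ on the varying curve with $x(c)=0$. The function $y(c)$ vanishes on $D$ but not identically. So $y(c)=\tau^n$ for a local equation $\tau$ of $D$.

The function $\tau$ and the actions of $C'$ and $T$ are part of a coordinate system. Hence there is a vector field $\xi$ that kills $\tau$ and the actions of $T$ and has $\eta_\xi|_{C'}(q)\ne0$. It fixes the image of $c$, so $\eta_\xi(c)=0$. This contradicts Lemma \ref{tree}.

In the last assertion, the dimension count gives $b_1=1$, and all components of positive genus are free. Any further node would give a node $q$ as above.
\end{proof}

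\subsection*{Splitting off a fiber}
Fix a curve $Z\subset X_0$. A \emph{good fiber} of a stable map is a connected component $T$ of the preimage of a smooth fiber not contained in $Z$, with the following properties. It has $p_a(T)=1$ and is not contracted. It meets the rest of the source only on one component, the \emph{core}. The core has genus at least two and is birational onto a curve that has multiplicity one in the cycle and is not contained in $Z$. Thus $T$ is a tooth together with trees of rational ghosts.

\begin{lem}\label{good}
For all $n,b,e$, the following holds once $h$ is large in terms of $m,n,b,e$. Let $B\to\PP^1$ be a fixed cover of genus at most $b$. Let $W$ be an irreducible variety, of dimension at least $h-e$, of birational maps $\Gamma\to X_0$ from smooth curves of genus $h$. Suppose that $\Gamma\to\PP^1$ factors through a map $\Gamma\to B$ of degree $n$. Then, for every $Z$, some stable limit of $W$ has a good fiber.
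\end{lem}

\begin{proof}
We use induction on $n$. The case $n=1$ is vacuous for $h>b$. Below, ``bounded'' means bounded in terms of $m,b,e$.

Take $N=e+1$ general fibers $F_j$. To contain a fiber is at most $md$ linear conditions. Let $W'$ be a component of the locus, in the normalized closure of $W$, of cycles containing all the $F_j$. Let $f$ be a stable limit over a general point of $W'$. Let $Z_i$ be the horizontal components of its image, and let $\nu$ be the number of fibers in its image that vary along $W'$. With $c=e+Nmd$, we have
\begin{equation}\label{count}
h-c\le\dim W'\le\nu+\sum g(Z_i)\le h .
\end{equation}
So the other contributions to the genus of $f$, from loops, ghosts and covers, add up to at most $c$.

We claim that $\nu$ is bounded. A piece of degree one over a disc in $\PP^1$ has genus zero on the nearby smooth curves. So a connected vertical subcurve containing a tooth is attached either at two or more points, or at a critical point of $\pi\circ f$. The first case occurs at most $c+m$ times. The ramification of the horizontal components over the normalizations of the $Z_i$ is bounded, by Riemann--Hurwitz. Finally, at most $c$ varying fibers pass through critical points of these normalizations, since each of them is one condition in \eqref{count}. This proves the claim.

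Suppose first that the horizontal part of the cycle is not integral. Some $Z_i$ has large genus. By \eqref{count}, it has multiplicity one and moves in bounded codimension in its Severi variety. Its normalization $\Gamma'$ has degree less than $n$ over $B$. Only boundedly many nodes on $\Gamma'$ lie over varying points of $\PP^1$, because each of them lies on a loop, or leads to a horizontal component, or leads to a vertical subcurve of positive genus. Fix these points and the images of all the other components, and add the corresponding curves to $Z$. Then $\Gamma'$ still moves in bounded codimension. By induction it has a limit with a good fiber, and this is also a good fiber of the corresponding limit of $f$.

Suppose now that the horizontal part is integral, with normalization $\Gamma'$ of genus $h'$. For each $j$, choose a noncontracted connected component $T_j$ of $f^{-1}(F_j)$. Say it meets $\Gamma'$ in $r_j$ points $q$, at which $\Gamma'\to\PP^1$ has local degrees $n_q$ with sum $k_j$. The piece around $T_j$ gives a family of divisors near $F_j$. Their restrictions to $F_j$ are sections of line bundles of degree $k_j$, so they contain $F_j$ on the zero set of $k_j$ functions. Put $R=\sum_{j,q}(n_q-1)q$. The forms $\eta_\xi$ tangent to the family of the curves $\Gamma'$ vanish on $R$. Therefore
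\[
h-e-\sum k_j\le\dim W'\le\nu+h^0(\omega_{\Gamma'}(-R)),\qquad
h\ge h'+\nu+\sum\big(p_a(T_j)+r_j-1\big).
\]
By Riemann--Roch,
\[
\sum_{j=1}^N\big(p_a(T_j)-1\big)\le e+h^0(R)-1 .
\]
If $h^0(R)=1$, some $T_j$ is a good fiber.

Otherwise, take a nonconstant $\varphi\in H^0(R)$. The curve $B$ is unramified over the points $\pi(F_j)$, so a function on $B$ with a pole at $q$ has a pole of order at least $n_q$ there. Hence $\BC(B)(\varphi)$ is the function field of a strictly larger cover $B'$. Its genus is bounded by Castelnuovo--Severi, so $B'\to\PP^1$ has a bounded number of moduli. We fix $B'$ and conclude by induction as before.
\end{proof}

We can now prove Proposition \ref{split}. Fix the images in $\PP^1$ of the marked points, which is at most $m$ conditions, and add their fibers to $Z$. Lemma \ref{good} gives a point $\zeta\in V_0$ and a limit with a good fiber $T$ free of marked points. Cut $T$ off by circles on the core that avoid $Z$. The resulting piece has genus one and no marked points on all nearby curves. So all limits over $\zeta$ have a good fiber, with the same tooth $E$ attached at the same points of $E$.

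Cut again along a circle around one node of $E$. We obtain a piece of genus zero with one boundary circle on $E$ and the others on the core. Cap its boundary circles with discs, and choose two points on the cap of $E$ and two on a cap of the core. Their cross ratio gives a holomorphic function near $\zeta$ that vanishes exactly when a node separates these two caps. Let $V_1$ be a component of its zero divisor through $\zeta$.

The general limit $f$ along $V_1$ retains a node of $T$ and has $b_1\le1$. Let $C'$ be its component that specializes to a curve containing the core. A tree of rational ghosts meets the rest of the curve at least three times. So there are three cases.
\begin{itemize}
\item $E$ is absorbed in $C'$. Then the retained node joins $C'$ to itself, and it is the only node by Lemma \ref{nobridge}. After normalizing it we still have a good fiber at $\zeta$, attached to the core at fewer points. We repeat the argument on $V_1$.
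\item $E$ and its ghosts meet $C'$ twice. Then $b_1=1$ and all components of positive genus are free. So $E$ meets $C'$ in two simple nodes, and there are no other nodes by Lemma \ref{nobridge}.
\item $E$ meets $C'$ once. This node is separating, hence not simple, so $E$ lies over a critical value of $C'$. By dimension, $f$ is of compact type and the other components of positive genus are free. Again there are no other nodes.
\end{itemize}
Since $T$ meets the core in at most $k$ points, the process ends with $g(\Gamma)\ge h-k$. \qed

\section{Proof of Proposition \ref{unique}}

In this section all curves lie on $X_0$.

\begin{lem}\label{smooth}
Let a stable map of genus $g$ consist of an immersed smooth curve $\Gamma$, teeth, and trivalent rational ghosts. Suppose that each tooth has a simple node on $\Gamma$ and at most one node that is not simple. Suppose that each node that is not simple is a tangency of a tooth with $\Gamma$ or lies on a ghost, and that each ghost joins either a tooth to two transversal branches of $\Gamma$, or two teeth to one branch. We also allow irreducible covers of a smooth fiber, of arithmetic genus two, attached to $\Gamma$ at three simple nodes. Then the space of stable maps is smooth of dimension $g$ at this point.
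\end{lem}

\begin{proof}
It suffices to show that the dual of the obstruction space,
\[
H^0\big(\ker(f^*\Omega_{X_0}\to\Omega_C)\otimes\omega_C\big),
\]
has dimension one. On a noncontracted component a section is $\varphi\,\sigma(df,\cdot)$, with $\varphi$ meromorphic. On an immersed component, $\varphi$ has at most simple poles, at the nodes. The residues are cotangent vectors of $X_0$, and they add up to zero at each node or ghost. At a simple node they therefore vanish, and the vanishing of the image in $\Omega_C\otimes\omega_C$ says that the two values of $\varphi$ agree.

On a tooth, $\varphi$ has at most one simple pole and so is constant. Then all residues vanish, and $\varphi$ is the same constant $c$ on $\Gamma$ and on the teeth. On a cover of genus two, $(\varphi-c)\,dz$ is a section of the dualizing sheaf with three zeros, so it vanishes.
\end{proof}

\begin{lem}\label{up}
Let $U$ be the component of a comb with a tooth $F$. For $g(U)\le g\le p_a(U)$, exactly one Severi component of genus $g$ contains $U$.
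\end{lem}

\begin{proof}
Smoothing the other teeth into $\Gamma$, we may assume that the comb is $\Gamma\cup F$. Its image is nodal. The components containing $U$ are obtained by gluing the two branches at some of the remaining nodes of the image and then smoothing. If $\Gamma$ is embedded, all choices of a given number of nodes are equivalent under the monodromy $S_k$.

Otherwise, let $a,b$ be the branches at a node of the image of $\Gamma$, and let $c$ be a third sheet. By monodromy, $F$ may be attached along $a$ and $c$. Consider the map with $a$ glued to $b$, and the comb with $F$ attached along $a,b,c$. As $F$ moves to the node, both tend to the same map, in which a ghost joins $a$, $b$ and $F$. By Lemma \ref{smooth} they lie on the same component. So all nodes give the same component of genus $g(U)+1$. It is again the component of a comb $\Gamma'\cup F$, and we conclude by induction.
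\end{proof}

We need the theorem of Kani \cite{Ka} (see also \cite{Bu}) that the covers of genus two and degree $\mu\ge2$ of a fixed elliptic curve that are surjective on $H_1$ form an irreducible family.

\begin{lem}\label{hurwitz}
Let $U$ be the component of a comb with two teeth $E_1,E_2$ of total degree $\mu$, and possibly other teeth. Suppose that $E_1$ and $E_2$ are both cyclic, or that one of them is $F$. Then:
\begin{enumerate}
\item $U$ is the component of a comb in which $E_1,E_2$ are replaced by $F$ and a cyclic tooth of degree $\mu-1$.
\item $U$ properly contains the component of a comb in which they are replaced by one cyclic tooth of degree $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{general}, we can move the two teeth to the same fiber in such a way that $E_1$ is attached along sheets $a,b$, $E_2$ is attached along sheets $a,c$, and their lattices generate $H_1(F)$. In the limit a ghost joins $E_1$, $E_2$ and $a$.

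This map is in the closure of the family $\mathcal H$ of maps obtained by attaching to $\Gamma$ a cover $T\to F$ as in Kani's theorem, at points over $a,b,c$. We claim that $\mathcal H$ is irreducible. For a general $T$, the choices of a translate of the cover and of three points form the fiber product of three translates of $T\to F$. These have disjoint branch loci, and for each of them the loops around the branch points generate a transitive group. So the fiber product is irreducible, and the claim follows.

The closure of $\mathcal H$ also contains the analogous limit of a comb as in (1). By Lemma \ref{smooth}, both limits are smooth points of the space of stable maps. This proves (1).

The closure also contains a map in which $T$ is a cyclic tooth $E$ with two points glued, their difference generating the kernel of $E\to F$. This is a smooth point too. The locus where the new node persists has dimension at least $g(U)-1$. The part of it where $E$ remains a tooth has dimension at most $g(U)-2$. Hence normalizing the node maps a component of this locus generically finitely, and so dominantly, to the component of a comb with $E$ attached three times. Dropping one attachment gives (2).
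\end{proof}

Let $V$ be standard of degree $k$, and let $\Gamma\cup F\cup E$ be a comb as in the definition, so that $g(\Gamma)+4<g(V)$. By Lemma \ref{up}, if $V$ contains the component $U$ of a comb with a tooth $F$, then it contains every Severi component of genus at most $g(V)$ that contains $U$.

Apply Proposition \ref{split} to $\Gamma$, carrying $F$ and $E$ along. We obtain $\Gamma'\cup E'$ with $g(\Gamma)-k\le g(\Gamma')<g(\Gamma)$. If $E'$ is attached once, attach it also at a transversal point. This raises the genus by one and gives a limit of combs, which is a smooth point by Lemma \ref{smooth}. In both cases, $V$ contains the component of a comb $\Gamma'\cup F\cup E\cup E'$.

By Lemma \ref{hurwitz}(1), applied to $F$ and $E'$, we may take $E'$ cyclic. By Lemma \ref{hurwitz}(2) we may then replace $E$ and $E'$ by one cyclic tooth. If $g(\Gamma')<h_1$, smooth nodes of the image of $\Gamma'$ until the genus is $h_1$ or no node is left. If the genus is now at least $h_1$, repeat the whole step.

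The degree of $E$ increases at each step, so the process ends. We conclude that $V$ contains the component of a comb
\begin{equation}\label{terminal}
\Gamma\cup F\cup E,\qquad \Gamma\text{ embedded},\quad h_1-k\le g(\Gamma)<h_1,\quad E\text{ cyclic}.
\end{equation}
Subtracting $F$ from a class of degree $k$ lowers its arithmetic genus by $k$. So the class of $V$ determines the class of $\Gamma$ and the degree of $E$.

By Proposition \ref{split}, $\Gamma-\mu F$ is nef for some $\mu>0$. Hence $\Gamma R\ge d$ for every irreducible curve $R$. As $\Gamma$ is ample and not hyperelliptic, it is very ample. The cyclic lattices of a given index form one orbit of $SL_2(\BZ)$. To give a comb \eqref{terminal}, we choose the teeth, then two points on each, and then $\Gamma$ through the four image points. These four points impose independent conditions on $|\Gamma|$, because $\omega_\Gamma$ separates any three points, and because both $\mathcal O_{X_0}(\Gamma)$ and $\mathcal O_{X_0}(\Gamma-F)$ restrict to complete very ample systems on a fiber. Indeed, $\Gamma-F$ is nef and big, and if $\Gamma-2F$ is not nef, we need only one of the two restrictions: moving one tooth to a general fiber makes its pair independent of the other pair, since $|\Gamma-F|$ is birational by Lemma \ref{general}. So these combs form an irreducible family. By Lemma \ref{up}, $V$ is unique. \qed

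\medskip
We record a consequence for later use.

\begin{lem}\label{tangent}
Let $V$ be standard and let $R$ be an irreducible curve. Let $V'$ be a normal finite cover of $V$ on which fewer than $d$ of the points over $R$ are marked, one of them being $q$. Then $V'$ has a divisor whose general curve is integral of genus $g(V)$ and simply tangent to $R$ at $q$. The point of tangency varies on $R$, and no other marked point lies there.
\end{lem}

\begin{proof}
Let $U\subset V$ be the component of \eqref{terminal}, and choose a component of its preimage in $V'$. Take a point of it over a general comb \eqref{terminal}. If $q$ lies on a tooth, move the comb until one of its nodes reaches $q$. Near that comb, the two points over $R$ close to the node are given by $uv=s$ and $u+v=c$, where $s,c$ are independent parameters on $U$. So they are exchanged by monodromy, and we may assume that $q\in\Gamma$.

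The class $\Gamma$ is very ample and $\Gamma R\ge d$. So we can move $\Gamma$ until $q$ meets an unmarked point in a simple tangency at a general point of $R$. This condition is transversal to the locus of combs, so it also holds at nearby integral curves of $U$. Near such a curve it defines a divisor of $V'$. The general curve of this divisor has genus $g(V)$. Otherwise it would be general in a Severi component, and hence transversal to $R$.
\end{proof}

\section{Proof of Proposition \ref{exist}}\label{last}

A \emph{limit component} of a family $\U$ is a component $D$ of the divisor $t=0$ in its normalization. Its dimension is the genus of $\U$. So its general stable map is of compact type, and all its components of positive genus are free. The rational components of its cycle are fixed, and we call their sum the \emph{rigid part}. A \emph{leaf} is a tooth with only one node. A \emph{tail} is a connected subcurve attached at one node and mapping onto a nodal fiber.

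Fix a family $\V$ of genus $g\ge g_0(m)$. Among its limit components, minimize first the $L$-degree of the horizontal rigid part, and then the $L$-degree of the whole rigid part. A limit component of a smaller family $\U\subset\V$ lies in one of $\V$, whose rigid part is no larger. So it cannot do better than this minimum, and we call it \emph{minimal} if it attains it. If the cycle at a point of a minimal component has no new rational components, then all limit components through that point have the same rigid part.

\subsection*{Finding a component of large genus}

\begin{lem}\label{order}
Near a general point of a limit component, take coordinates $(\tau,a)$, where $t=\tau^n$ and $a$ is the vector of actions. Near a general point of a noncontracted component, the curve is a graph $y=y_0(x,a)+O(t)$.
\end{lem}

\begin{proof}
Fix $a$. Lift $\sigma$ locally to $2$-forms on $\X$, and write their pullbacks to the family of curves as $(d\tau/\tau)\wedge\eta$. Two lifts differ by a multiple of $dt$. So the local forms $\eta$ define a section of the relative dualizing sheaf modulo $t$. Its A-periods are $\tau\,da_i/d\tau=0$, so it vanishes modulo $t$. In Darboux coordinates it equals $\pm\tau(\partial y/\partial\tau)\,dx$.
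\end{proof}

\begin{lem}\label{noleaf}
A minimal limit component $D$ of $\V$ with the least number of teeth has no leaves.
\end{lem}

\begin{proof}
Let $E$ be a leaf of degree $\mu$ over $w=w_E$. Its node maps to a smooth point $x_E$ of a horizontal component $R$ of the cycle. Let $\eta_E$ be the family of forms that tends to $dz$ on $E$ and has zero A-periods on the other components. It is a multiple of the form given by $\partial/\partial a_E$, so it is $O(t)$ on the components over $R$, by Lemma \ref{order}.

Take the limit of $\eta_E/t$ on these components, and then its trace to the normalization $\widetilde R$. By Lemma \ref{tree}, the only possible pole is at $x_E$. On a circle in $E$ around the node we have $w-w_E=O(t)$. So, by \eqref{neck},
\[
\oint(w-w_E)\,\eta_E=\pm\mu t+o(t),\qquad \oint(w-w_E)^j\eta_E=O(t^2)\quad(j\ge2).
\]
Hence the trace has principal part $\pm\frac{\mu}{2\pi i}\,dw/(w-w_E)^2$.

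Since $R$ has degree at least two, $\widetilde R\to\PP^1$ has a critical point. Move $x_E$ to it, keeping the other free components fixed, and let $\zeta\in D$ be the limit. In a local coordinate $x$ on $\widetilde R$, the principal part has coefficient proportional to $1/w'(x_E)$. So the value of the trace at a general point $r\in R$ grows like a negative power of the distance to $\zeta$. For any form $\eta$, let $\Theta(\eta)$ be the sum of $\eta/dx$ over the points of the curve on a fixed transversal to $R$ at $r$. This is a holomorphic section of the dual of the Hodge bundle near the limits over $\zeta$.

Suppose that $R$ is rational. By minimality, all limit components through $\zeta$ have the same horizontal rigid part. So $\Theta=O(t)$ at their general points, by Lemma \ref{order}. For the Hodge norm, $\log\|\Theta/t\|$ is plurisubharmonic, and it is bounded above near the general point of every divisor. By normality it is bounded above near $\zeta$ \cite{GR}. But $\|\eta_E\|$ grows at most logarithmically along $D$. This is a contradiction.

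Suppose that $R$ is not rational. Its critical values vary, so at $\zeta$ the tooth lies over a smooth fiber. By the choice of $D$, it remains a tooth on every limit component through $\zeta$. By Lemma \ref{order}, $\Theta(\eta_E)/t$ is then holomorphic at $\zeta$. This is again a contradiction.
\end{proof}

Such a $D$ has at most $m$ horizontal components, and hence fewer than $m$ teeth. So it has fewer than $2m$ free components, and one of them, $\Gamma$, has genus at least $h_1+14m^3d$.

\subsection*{Three operations}
Let $D$ be a minimal limit component of $\U\subset\V$, with a horizontal component $\Gamma$ of large genus.

\emph{Descent.} Suppose that along a divisor of $D$ the curve $\Gamma$ acquires a node, or becomes a comb $\Gamma'\cup E$ with nothing else attached to $E$. Let $s$ be the parameter of a new node. The divisor $s=0$ dominates $\Delta$, because limit components are of compact type. For $t\ne0$ there is no curve in a multiple of the class $F$, so on this divisor the node joins a component to itself. By Lemma \ref{nobridge}, the divisor covers a family of genus one less. Our divisor of $D$, with the node normalized, is a limit component of that family.

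\emph{Detaching.} Suppose that along a divisor of $D$ the curve $\Gamma$ becomes $\Gamma'\cup E$, with $E$ attached only at a tangency. Then $\pm\mu t=s\kappa$ by \eqref{neck}. So $s=0$ gives a limit component on which $E$ is a leaf.

\emph{Merging.} Let a node join $\Gamma$ to another free component. It is simple, so $bt=s\kappa$ with $b\ne0$. Suppose that the two components become tangent at this node along a divisor of $D$, without degenerating. Then $\kappa=0$ gives a limit component. The node is smoothed on it, since free components are transversal. In particular, a leaf on $\Gamma$ can be merged with $\Gamma$ at a critical point.

Descent, detaching and merging a leaf do not change the rest of the curve. By minimality the rigid part stays the same, and by \eqref{neck} the other nodes between free components persist. The other nodes on $\Gamma$ lie at transversal intersections, so their number stays the same.

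Now apply Proposition \ref{split}, with the other free components fixed and the nodes on $\Gamma$ marked. After some descents and possibly a detaching, we obtain \emph{a new leaf on $\Gamma$, at the cost of lowering $g(\Gamma)$ by at most $md$.}

\subsection*{Passing a leaf through a nodal fiber}
Fewer than $m$ nodes on $\Gamma$ lead to horizontal components, and $\Gamma$ has degree greater than $m$. So points $q$ as in the next lemma always exist.

\begin{lem}\label{nodal}
Let $D$ be a limit component of $\U$, and let $\Gamma$ be a component of genus $>2md$ carrying a leaf $E$. Let $q\in\Gamma$ be a point on a nodal fiber at which either nothing or a tail is attached.
\begin{enumerate}
\item $\U$ has a limit component that differs from $D$ only in that nothing is attached at $q$ and $E$ is replaced by a cyclic leaf.
\item There is a family $\U'\subset\U$ of genus one less with a limit component in which $E$ has become part of a tail at $q$.
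\end{enumerate}
\end{lem}

\begin{proof}
Move the node of $E$ to $q$, and let $\zeta$ be the limit. The other free components are general at $\zeta$. The boundary of a Severi component has smaller dimension than the component, so they persist on every limit component through $\zeta$. We keep their actions fixed, which leaves a surface germ $G$.

Let $P$ be the piece cut off by a circle around $q$. It has genus one and degree one. So on every limit component through $\zeta$ it consists of a disc, a leaf, and possibly a tail.

\emph{Coordinates.} Consider the infinite cyclic cover of a neighborhood of the nodal fiber in $\X$, with deck transformation $\gamma$. For $t=0$ it has Tate coordinates $(x_0,w)$, with $x_0\circ\gamma=wx_0$. Near a long finite chain of $(-2)$-curves, the family is a simultaneous resolution of a deformation of an $A_r$ singularity \cite{A}. So $w$ and $x_0$ extend, and there are charts $(x_j,x_{j+1}^{-1})$ with
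\[
x_j/x_{j+1}=w-c_j(t).
\]
Here and below $j$ runs over a fixed finite range. Each curve of the chain has period $t$. So, after rescaling $t$ and translating $w$, we have $c_j=jt+O(t^2)$. The function $(w\circ\gamma-w)/t$ is holomorphic, and it equals $1$ on the chain. All error terms below refer to points of $G$ tending to $\zeta$.

The image of $H_1(P)$ in the deck group is $\ell\BZ$ for some $\ell>0$. Take the boundary of $P$ to be a circle $|w|=\mathrm{const}$, and cap it with the exterior of this circle. We obtain a curve $\BC^*/\lambda^\BZ$, where $\lambda$ is holomorphic on $G$ and $\lambda(\zeta)=0$. Let $u$ be the coordinate on $\BC^*$, so that $u\mapsto\lambda u$ corresponds to $\gamma^\ell$. We place the pole of $w$ at $u=1$, on the cap along whose boundary $x_0$ is a unit.

Let $w_+$ and $w_-$ be the means of $w$ on the circles $|u|=|\lambda|^{1/2}$ and $|u|=|\lambda|^{-1/2}$. For $2\le|u|\le1/(2|\lambda|)$ we have $w(\lambda u)-w(u)=\ell t+o(t)$. Comparing Laurent coefficients gives
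\begin{equation}\label{w}
w_+-w_-=\ell t+o(t),\qquad w=w_++(w_+-w_-)\frac{u}{1-u}+o(t)
\end{equation}
on the annulus between the two circles. For $t=0$, the number $w_+$ is the position of the leaf. So $(w_+,t):G\to\BC^2$ is finite.

\emph{A formula for $\lambda$.} Fix a small $\varepsilon>0$. Let $G^\circ\subset G\setminus\{\zeta\}$ be defined by $|w_+-jt|\ge\varepsilon|t|$ for all relevant $j$. On $G^\circ$, by \eqref{w}, the function $w$ takes each value $c_j$ exactly once on the annulus. These points are the only possible zeros and poles of $x_0$. Let $\nu_j$ be the orders of $x_0$ there, extended by zero to all $j\in\BZ$. On the outer circle,
\begin{equation}\label{deck}
x_0(\lambda u)=(1+o(1))\,x_0(u)\prod_{j=0}^{\ell-1}(w_+-c_j).
\end{equation}
Indeed, the coordinates of a chart agree with their transforms under $\gamma^\ell$ up to $O(t)$. Their product $w-c_j$ has size at least about $\varepsilon|t|$ and agrees with its transform up to $o(t)$. So the ratios tend to $1$, first for the larger coordinate and then for the other.

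By \eqref{deck}, $x_0$ has the same winding number $n$ on both circles. So $\sum\nu_j=0$, and
\[
x_0=u^ne^{\varphi}\prod_j(w-c_j)^{\nu_j}
\]
with $\varphi$ holomorphic off the cap. The cap shrinks to $u=1$, and $\varphi$ has bounded oscillation on its boundary. Hence the means of $\varphi$ on the two circles differ by $o(1)$. Substituting in \eqref{deck} gives
\begin{equation}\label{lambda}
\lambda^n=(1+o(1))\prod_j(w_+-jt)^{e_j},\qquad e_j=\mathbf 1_{0\le j<\ell}-\nu_j+\nu_{j-\ell}.
\end{equation}
The integers $n$ and $\nu_j$ are locally constant on $G^\circ$, and every connected component of $G^\circ$ meets $t=0$.

\emph{Proof of} (1). For $t=0$ the leaf is the isogeny $\BC^*/\lambda^\BZ\to\BC^*/w^\BZ$ given by $u\mapsto u^n$. Here $n>0$ and $n\log\lambda=\ell\log w+2\pi ib$ for an integer $b$. The lattice is spanned by $(n,0)$ and $(b,\ell)$. Fix a very small $t\ne0$, and move $w_+$ in from a general value, once around $jt$, and back. By \eqref{lambda}, this changes $b$ to $b+e_j$. Since $\sum_{\ell\mid j}e_j=1$, we can reach a limit component with $b=1$. Its leaf is cyclic.

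By Lemma \ref{general}, we can move a cyclic leaf so that $\ell=1$, and we repeat the construction in this position. Now $\sum e_j=1$. Choose a component of $G^\circ$ with $n$ maximal. By \eqref{lambda}, $|\lambda|\le C|t|^{1/n}$ over the circles $|w_+-jt|=|t|/4$, with $C$ independent of $\varepsilon$. By the maximum principle, the same bound holds inside them. Letting $\varepsilon\to0$ in \eqref{lambda}, we get $e_j\ge0$ for all $j$ on the chosen component.

So $e_j=1$ for a single $j$, and this $j$ equals $\sum je_j=\sum\nu_j=0$. Hence all $\nu_j$ vanish. On the corresponding limit component, $x_0$ and $x_0^{-1}$ stay bounded on a disc around $q$, by the maximum principle. So no tail forms at $q$. The leaf is cyclic because $\ell=1$.

\emph{Proof of} (2). Let the other actions vary again. The divisor $\lambda=0$ is not a limit component, so it dominates $\Delta$. As in a descent, it covers a family $\U'$ of genus one less, and the points $\zeta$ form a limit component of $\U'$.
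\end{proof}

\begin{lem}\label{standard}
Let $D$ be minimal and without leaves, and let $\Gamma$ have genus at least $h_1+7md$. Then no tail is attached to $\Gamma$. Moreover, after passing to a smaller family, we can replace $\Gamma$ by the general member of a standard component of genus at least $g(\Gamma)-7md$, without changing the rest of the curve.
\end{lem}

\begin{proof}
Create seven leaves on $\Gamma$, and call the resulting family $\U$. By Lemma \ref{nodal}(1) and minimality, $\Gamma$ carries no tail, and we can make all the leaves cyclic. Apply Lemma \ref{nodal}(2) to three of them at the same point $q$. This gives a family $\U'$ of genus three less. Absorb the tail with a fourth leaf, and merge this leaf with $\Gamma$. We reach a minimal limit component of $\U'$ with three cyclic leaves.

By construction, $\U'$ is covered by a subvariety of the normalization of $\U$. Let $\N$ be the normalization of this subvariety. It is finite over $\U'$, so the steps above lift to $\N$. Along $\N$, the stable limits of $\U$ have three more handles than the curves of $\U'$. The genus of a piece is constant. So these handles lie first in the piece at $q$, then in the piece around the fourth leaf, and finally on the new $\Gamma$. The image of this $\Gamma$ is reduced and nodal. So the limit of $\U$ is $\Gamma$ glued to itself at three nodes, together with the leaves and the rest.

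Move a leaf to one of these nodes along the branch $a$, and call the other branch $b$. A trivalent ghost appears, with node parameters $s_a,s_b,s_E$, and $s_b=0$ on $\N$. On the divisor $s_a=0$ of $\N$ the tooth is split off, so $t=0$ there. By dimension, the tooth is general on this divisor, so $s_E\ne0$. Thus the tooth is now attached along both $a$ and $b$.

Doing this three times, we find in the central fiber of $\U$ a comb with three cyclic teeth, together with the rest of the curve. A limit component of $\U$ containing these maps is of compact type. So it smooths the comb into the general member of its component, which is standard by Lemma \ref{hurwitz}(2) followed by Lemma \ref{hurwitz}(1).
\end{proof}

\subsection*{Absorbing the rest of the curve}

\begin{lem}\label{progress}
Let $D$ and $\Gamma$ be as in the conclusion of Lemma \ref{standard}, and suppose that there is a node $q$ on $\Gamma$. Then the same family has a minimal limit component without leaves that has either fewer free components, or the same number of free components and more nodes on $\Gamma$. The genus of $\Gamma$ does not decrease.
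\end{lem}

\begin{proof}
Every node on $\Gamma$ leads to a horizontal component, so there are fewer than $m$ of them. Let $R$ be the image of the first noncontracted components beyond $q$. By Lemma \ref{tangent}, $D$ has a divisor along which $\Gamma$ becomes tangent to $R$ at $q$. Let $\zeta$ be a general point of this divisor. If $R$ is not rational, we merge the two components.

Let $R$ be rational. All limit components through $\zeta$ are minimal. Suppose that none of them is as required. Then, on each of them, the maximal connected rational subcurve $T$ beyond $q$ remains connected and is attached to $\Gamma$ at a single node, which we again call $q$.

Mark two points $c,c'$ of $T$ on fixed transversals at two general points of $R$. For forms $\eta$ with zero A-periods off $\Gamma$, put
\[
\Xi(\eta)=\int_c^{c'}\eta,
\]
with the path taken in the piece around $T$. This is a holomorphic family of linear functionals near $\zeta$. Fix $t$ and the actions of the other free components. Then $\xi\mapsto\Xi(\eta_\xi)$ is a $1$-form, obtained by integrating $f^*\sigma$ along arcs whose ends move on fixed curves. So it is closed.

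Choose a limit component $D'$ through $\zeta$ along which the order of vanishing $\alpha$ of $\Xi$, relative to that of $t$, is smallest. After extracting a root of $t$, the functional $\Xi/t^\alpha$ is holomorphic near $\zeta$. Its restriction $\upsilon$ to $D'$ is nonzero and closed. By Lemma \ref{tree}, the leading term of $\Xi(\eta)$ comes from the component of the path from $c$ to $c'$ that is nearest to $\Gamma$. If $\eta(q)\ne0$, it is the integral between two distinct points of a form with one double pole on $\PP^1$. So it is nonzero, and its order does not depend on $\eta$. Therefore $\upsilon$ is a multiple of evaluation at $q$.

Let $x_q$ be the coordinate of $f(q)$ on $R=\{y=0\}$. Then
\[
dx_q(\xi)=\pm(\eta_\xi/dy)(q).
\]
So $\upsilon=\varphi\,dx_q$ for a meromorphic function $\varphi$, and $d\varphi\wedge dx_q=0$. Since $x_q$ is not constant along the divisor of tangency, $\varphi$ is finite and nonzero at its general point $\zeta$. But $dy$ vanishes at $q$ when $\Gamma$ is tangent to $R$. Hence $\upsilon$ is unbounded near $\zeta$ as a functional on forms. This is a contradiction.
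\end{proof}

Start from the component in Lemma \ref{noleaf}, and apply Lemmas \ref{standard} and \ref{progress} alternately. There are always fewer than $2m$ free components and fewer than $m$ nodes on $\Gamma$. So there are at most $2m^2$ rounds, and each lowers $g(\Gamma)$ by at most $7md$. Since we started with $g(\Gamma)\ge h_1+14m^3d$, the lemmas apply throughout.

At the end $\Gamma$ has no node, so it is the whole curve. Thus the central fiber of $\V$ contains a standard component $U$ of class $mL$. A component of the central fiber that contains $U$ has dimension $g$, and its general curve is integral of genus at most $g$. So it is a Severi component of genus $g$, and it is standard. \qed

\end{document}
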